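\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\bC}{\bar C}
\newcommand{\bc}{\bar c}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title{Parabolic Harnack inequality at infinite P\'eclet number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper constructs, for every $d\ge2$ and $\alpha\in(0,1)$, a periodic divergence-free vector field $b\in C^\alpha(\R\times\R^d)$ such that the equation $\partial_tu+b\cdot\nabla u=\kappa\dv(A\nabla u)$ satisfies a parabolic Harnack inequality with a constant independent of $\kappa\in(0,1]$. The matrix $A$ is measurable, time-dependent and possibly non-symmetric, with prescribed ellipticity. The heat propagator obeys two-sided bounds at the scale $t^{1/(1-\alpha)}+(\kappa t)^{1/2}$. As $\kappa\to0$ it converges to a limit that does not depend on $A$. The limit is the continuous transition density of a Markov process of walk dimension $1-\alpha$ whose paths solve $\dot x=b(t,x)$.
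\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A parabolic Harnack inequality determines how heat spreads, and it forces solutions to be H\"older continuous. After Moser \cite{Mos64} and Aronson \cite{Aro68} had treated uniformly parabolic equations, Grigor'yan \cite{Gri91}, Saloff-Coste \cite{SC92} and Sturm \cite{Stu96} traced the inequality to volume doubling and the Poincar\'e inequality. On fractal-type spaces the time $r^2$ needed to cross a ball is replaced by $\Psi(r)=r^\beta$, and there are analogous characterizations \cite{BBK06,EB26}. For symmetric diffusions the walk dimension $\beta$ is at least $2$; see \cite{KM23}.

Lierl \cite{Lie18} extended the theory to time-dependent non-symmetric forms. In her work the skew-symmetric part is a perturbation. The Harnack inequality and its scaling come from a symmetric reference form, and the constants deteriorate when the drift dominates. It is natural to ask whether the skew-symmetric part can itself be the source of a Harnack inequality. We study this question for the forms
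\[
\mathcal E_t(f,g)=\kappa\int A\nabla f\cdot\nabla g\,dx+\int (b\cdot\nabla f)\,g\,dx,\qquad \dv b=0,
\]
that is, for the equation
\begin{equation}\label{eq:main}
\partial_tu+b\cdot\nabla u=\kappa\dv(A\nabla u).
\end{equation}
At $\kappa=0$ the form is purely skew-symmetric. If $b$ is Lipschitz, the equation then only rearranges its initial datum, and no estimate of Harnack type survives. We show that for suitable H\"older continuous $b$ the estimates of Nash, Moser and Aronson all survive, with a new scaling.

We prove three main results. Fix $d\ge2$, $\alpha\in(0,1)$ and an ellipticity constant $\Lambda$, and put
\begin{equation}\label{eq:rho}
\beta=1-\alpha,\qquad \rho(\tau)=\tau^{1/\beta}+(\kappa\tau)^{1/2}.
\end{equation}
The inverse function of $\rho$ is comparable to $\Psi(r)=\min\{r^{1-\alpha},r^2/\kappa\}$. The results concern one deterministic divergence-free field $b\in C^\alpha(\R\times\R^d)$, periodic in time and space. They are uniform in $\kappa\in(0,1]$ and in the measurable matrix $A(t,x)$ of ellipticity $\Lambda$. For $\alpha'<\alpha$, the field can be taken arbitrarily close in $C^{\alpha'}$ to any smooth periodic divergence-free field.

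The first result is the parabolic Harnack inequality (Theorem \ref{thm:PHI}). For $0<\tau\le1$, every non-negative local weak solution of \eqref{eq:main} in a cylinder of duration $4\tau$ and radius $L\rho(\tau)$ satisfies
\[
\sup_{Q^-}u\le C\inf_{Q^+}u .
\]
Here $Q^\pm$ have radius $\delta\rho(\tau)$ and are separated by a time gap $\tau$, and $\delta,L$ are fixed. The drift can move a particle by a distance $\tau\gg\tau^{1/\beta}$, so the cylinders have to travel with the flow. They follow the trajectories of a Lipschitz approximation $b^\tau$ of $b$. It follows that bounded local solutions are H\"older continuous uniformly in $\kappa$ (Corollary \ref{cor:holder}).

The second result is a two-sided bound for the heat propagator (Theorem \ref{thm:HK}). If $\Phi^\tau$ is the flow of $b^\tau$ and $t-s=\tau\le1$, then
\[
\frac{c}{\rho(\tau)^d}\,1_{\{|y-\Phi^\tau_{s,t}x|\le c\rho(\tau)\}}
\le p(t,y,s,x)\le
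\frac{C}{\rho(\tau)^d}\exp\Big(-\frac{(|y-\Phi^\tau_{s,t}x|-C\tau^{1/\beta})_+^2}{C\kappa\tau}\Big).
\]
For $\alpha=1/3$ this is a pointwise form of Richardson's $t^3$ law \cite{Ric26}, valid from every point and every starting time. No $C^\alpha$ field spreads mass faster; see the variance bound in \cite{HR25}. The estimate also gives the dissipation of every $L^2$ datum on every such time interval, up to constants (Corollary \ref{cor:diss}).

The third result is that $p$ converges as $\kappa\to0$, without passing to a subsequence, and that the limit does not depend on $A$ (Theorem \ref{thm:limit}). The ill-posed equation $\dot x=b(t,x)$ thus has a distinguished random solution. It is a Markov process with $C^1$ paths that preserves Lebesgue measure, and its transition density is continuous and satisfies the above bounds with $\kappa=0$.

The closest earlier work comes from scalar turbulence. Deterministic fields whose dissipation persists as $\kappa\to0$ were constructed in \cite{DEIJ22,CCS23}. Armstrong and Vicol \cite{AV25} obtained, for $\alpha<1/3$, an example with infinitely many simultaneously active scales; there the limit $\kappa\to0$ is not unique. Burczak, Sz\'ekelyhidi and Wu \cite{BSW26} combined anomalous dissipation with uniform H\"older bounds of nearly optimal exponent for the Cauchy problem. For every $\alpha<1$, Hess-Childs and Rowan \cite{HR25} proved Richardson's law for the variance of particles released at time zero, and a uniform bound in $L^2_tH^s_x$. Their solutions are not uniformly H\"older continuous. For random drifts we mention \cite{LR02} on the white-in-time model, \cite{FM26,OU26} on dispersion and dissipation in time-correlated models, and \cite{ABK26}. The last paper proves elliptic H\"older estimates, uniform in the diffusivity, in a regime where $\beta$ is close to $2$. To our knowledge, neither a Harnack inequality nor two-sided pointwise bounds uniform in $\kappa$ were known for any continuous velocity field.

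Our field is built for the purpose. It depends on $\Lambda$, and we do not claim that it solves a fluid equation. The H\"older exponent we obtain for solutions is small.

Moser iteration is not available here, since the symmetric part of $\mathcal E_t$ disappears with $\kappa$. We use an induction from small scales to large ones. As in \cite{AV25}, each scale is inserted in the Lagrangian coordinates of the larger ones. As in \cite{HR25}, the evolution is compared with averaging over cells. Our eddies are made of rotations, in the manner of \cite{Dep03,YZ17}, and mixing is turned into dissipation by the comparison idea of \cite{CKRZ08}. The main point is that mixing across a scale ratio $2^k$ costs only a power of $k$, while the leakage between cells is exponentially small in $k$. Hence a burst of eddies is exponentially close to a conditional expectation \emph{in operator norm}. This is strong enough to reproduce pointwise bounds at the next scale with no loss in the constants. The limit is unique because forward and backward solutions dissipate at different times, which makes the passage from one scale to the next a contraction.

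\medskip
\textbf{Structure of the paper.}
Section \ref{sec:forms} collects estimates that hold for all divergence-free drifts. The field $b$ is defined in Section \ref{sec:construction}. Section \ref{sec:iteration} contains the induction, whose outcome is Proposition \ref{prop:window}. We deduce the bounds for the propagator in Section \ref{sec:HK} and the Harnack inequality in Section \ref{sec:PHI}. Section \ref{sec:limit} treats the limit $\kappa\to0$.

\section{Non-symmetric forms and bistochastic kernels}\label{sec:forms}

The letters $c,C$ denote positive constants that depend only on $d,\alpha,\Lambda$. We write $\|\cdot\|$ for the norm of $L^2(\R^d)$ and for the operator norm on this space. By $\phi_r$ we denote a standard mollifier in the space variable, supported in $B(0,r)$.

\subsection{Time-dependent forms with drift}\label{ssec:forms}
Let $\A(\Lambda)$ be the set of measurable maps $A:\R\times\R^d\to\R^{d\times d}$ with $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|A\xi|\le\Lambda|\xi|$ for all $\xi$. Let $A\in\A(\Lambda)$ and $\kappa>0$, let $v$ be bounded, measurable and divergence-free, and consider
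\begin{equation}\label{eq:general}
\partial_tu+v\cdot\nabla u=\kappa\dv(A\nabla u).
\end{equation}
We use the following classical facts \cite{Aro68}. Local weak solutions are continuous and obey the comparison principle. The transition operators $P_{s,t}$, $s<t$, have a positive continuous kernel $p(t,y,s,x)$. It satisfies the Chapman--Kolmogorov identity, solves \eqref{eq:general} in $(t,y)$, and solves the adjoint equation in $(s,x)$. If $\kappa=1$, $1\le t-s\le4$ and $|x-y|\le1$, then $p$ is bounded below by a positive constant depending only on $d$, $\Lambda$ and a bound for $\|v\|_\infty$.

Since $\dv v=0$, the adjoint equation is again of the form \eqref{eq:general} after reversing time. In particular, $p$ has integral one in $x$ and in $y$. For $u(t)=P_{s,t}f$ we have
\begin{equation}\label{eq:energy}
\|f\|^2-\|P_{s,t}f\|^2=2\kappa\int_s^t\!\!\int A\nabla u\cdot\nabla u .
\end{equation}
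If $X_t$ is the flow of a bounded Lipschitz divergence-free field $v_0$, then $u(t,X_t(x))$ solves an equation of the same type. Its coefficients are
\begin{equation}\label{eq:change}
(\nabla X_t)^{-1}(v-v_0)\circ X_t\qquad\text{and}\qquad(\nabla X_t)^{-1}(A\circ X_t)(\nabla X_t)^{-T}.
\end{equation}

\begin{lemma}\label{lem:davies}
Let $\Theta:\R^d\to\R^d$ be $2$-Lipschitz and $a=\int_s^t\|v\cdot\nabla\Theta\|_\infty$. Then
\[
p(t,y,s,x)\le\frac{C}{(\kappa(t-s))^{d/2}}\exp\Big(-\frac{(|\Theta(y)-\Theta(x)|-a)_+^2}{C\kappa(t-s)}\Big).
\]
\end{lemma}

\begin{proof}
This is Davies' method. Let $\xi\in\R^d$, let $\psi$ be a bounded truncation of $\xi\cdot\Theta$, and let $u\ge0$ be a solution with bounded integrable datum. Put
$f(t')=\exp(\psi-|\xi|\int_s^{t'}\|v\cdot\nabla\Theta\|_\infty)\,u(t')$.
For $j\ge1$, the drift contributes $2j\int f^{2j}\,v\cdot\nabla\psi$ to the derivative of $\int f^{2j}$. This is absorbed by the time-dependent factor in $f$. The Cauchy--Schwarz inequality therefore gives
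\[
\frac{d}{dt'}\int f^{2j}\le-c\kappa\int|\nabla f^j|^2+C\kappa j^2|\xi|^2\int f^{2j}.
\]
The same holds for the adjoint equation. From these inequalities and Nash's inequality, the iteration in \cite[Section 1]{FS86} yields
\[
e^{\psi(y)}p(t,y,s,x)e^{-\psi(x)}\le C(\kappa(t-s))^{-d/2}\exp\big(C\kappa|\xi|^2(t-s)+|\xi|a\big).
\]
Remove the truncation and optimize over $\xi$.
\end{proof}

\begin{lemma}\label{lem:H1}
For $g\in H^1(\R^d)$, both $\|P_{s,t}g-g\|$ and $\|P_{s,t}^*g-g\|$ are at most
\[
2\int_s^t\|v\cdot\nabla g\|+C(\kappa(t-s))^{1/2}\|\nabla g\|.
\]
\end{lemma}

\begin{proof}
Test the equation with $e=P_{s,\cdot}\,g-g$. This gives
$\frac12\frac{d}{dt}\|e\|^2\le\|v\cdot\nabla g\|\,\|e\|+C\kappa\|\nabla g\|^2$.
Integrate and solve for $\sup\|e\|$. The adjoint is treated in the same way.
\end{proof}

\subsection{Range and dissipation}
\begin{definition}
A kernel $S(y,x)\ge0$ is \emph{bistochastic} if it has integral one in each variable. It acts by $Sf(y)=\int S(y,x)f(x)\,dx$. It has \emph{range} at most $r$ if
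\[
\sup_y\int S(y,x)|y-x|^2dx\le r^2\quad\text{and}\quad\sup_x\int S(y,x)|y-x|^2dy\le r^2 .
\]
Its \emph{dissipation} is $D_S(f)=\|f\|^2-\|Sf\|^2$.
\end{definition}

Bistochastic kernels are contractions on every $L^p$. The range is subadditive under composition, and a composition is bounded by the supremum of any one of its factors. Moreover,
\begin{equation}\label{eq:D}
D_S(f)=\int\big(S(f^2)-(Sf)^2\big)\,dy=\frac12\iint(S^*S)(x,x')\,|f(x)-f(x')|^2\,dx\,dx' .
\end{equation}
We measure the oscillation of $f\in L^2$ at scale $r$ by
\[
[f]_r=\inf_{g\in H^1}\big(\|f-g\|+r\|\nabla g\|\big).
\]
This is a norm with $[f]_r\le\|f\|$ and $[f]_r\le[f]_{ar}\le a[f]_r$ for $a\ge1$. Its square is comparable to $\int\min\{1,r^2|\xi|^2\}|\hat f(\xi)|^2d\xi$.

\begin{lemma}\label{lem:kernel}
Let $S$ be bistochastic.
\begin{enumerate}
\item If $E$ averages over the cubes of a partition of $\R^d$ into cubes of side at most $2r$, then $\|f-Ef\|\le C[f]_r$.
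\item If $S$ has range at most $r$, then $\|Sf-f\|^2+D_S(f)\le C[f]_r^2$.
\item If $S(y,x)\ge ar^{-d}$ for $|y-x|\le r$, then $a^2[f]_r^2\le CD_S(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the Poincar\'e inequality on cubes.

The left side in (2) equals $I(f)=\iint S(y,x)|f(x)-f(y)|^2$. Clearly $I(f-g)\le4\|f-g\|^2$. For $g\in H^1$ we have $|g(x)-g(y)|\le C|x-y|(M(x)+M(y))$ almost everywhere, where $M$ is the maximal function of $|\nabla g|$; see \cite{BH93}. Hence $I(g)\le Cr^2\|\nabla g\|^2$.

In (3) we have $(S^*S)(x,x')\ge ca^2r^{-d}$ for $|x-x'|\le r$. The choice $g=\phi_r*f$ shows that $[f]_r^2\le Cr^{-d}\iint_{|x-x'|\le r}|f(x)-f(x')|^2$. Now use \eqref{eq:D}.
\end{proof}

\section{Construction of the drift}\label{sec:construction}

The construction involves two integers. The even integer $q$ will be chosen in the proof of Proposition \ref{prop:window}, in terms of $d,\alpha,\Lambda$ only. The integer $k$ is chosen last. It is subject to finitely many largeness conditions, each depending only on $d,\alpha,\Lambda,q$. The constants $c,C$ never depend on $k$. Until $q$ is fixed, dependence on $q$ is displayed. We put $h=2^{-k}$.

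\subsection{A mixing cycle}
\begin{lemma}\label{lem:mixer}
There is a Lipschitz divergence-free field $W:[0,1]\times\R^d\to\R^d$ that vanishes outside $(0,1)\times(0,1)^d$, satisfies $\|W\|_\infty+\|\nabla W\|_\infty\le Ck^4$, and has the following property. Let $f\in L^2((0,1)^d)$ have mean zero, let $f_t$ be its transport by the flow of $W$, and let $E$ average over the dyadic cubes of side $h$. Then
\[
\|f\|^2\le4\sum_{i=0}^{2dk-1}\|(1-E)f_{i/(2dk)}\|^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an approximate half turn.} Let $l$ be a large even integer and $H=(x_1^l+x_2^l)^{2/l}$. On $[-1,1]^2$ we have $|\nabla H|\le C$ and $|\nabla^2H|\le Cl$. By homogeneity, $\{H\le e\}$ has area $ae$ for some $a\in[2,4]$. So all non-trivial orbits of $\nabla^\perp H$ have period $a$. As this field is odd, its flow at time $a/2$ is $(x_1,x_2)\mapsto(-x_1,-x_2)$. Let $\zeta$ equal $1$ on $[0,1-1/l]$, vanish on $[1,\infty)$, and be affine in between. The field
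\[
\tfrac a2\,\zeta(H)\,\zeta(x_3^2)\cdots\zeta(x_d^2)\,(\nabla^\perp H,0,\dots,0)
\]
is divergence-free and $Cl$-Lipschitz, and it vanishes outside $(-1,1)^d$. Its time-one map is the half turn in $(x_1,x_2)$, except on a subset of the cube of measure at most $C/l$.

\emph{Step 2: mixing one function.} On the unit cube let $\omega_i(x)=\operatorname{sign}\sin(2^i\pi x_1)$. The half turn of the box $[\frac14,\frac34]\times[0,1]^{d-1}$ carries $\omega_1$ to $\omega_2$. Performed in every dyadic cube of side $2^{1-i}$, it carries $\omega_i$ to $\omega_{i+1}$. Do this for $i=1,\dots,k$, using affine copies of the field from Step 1. These $k$ moves carry $\omega_1$ to a function at $L^1$-distance at most $Ck/l$ from $\omega_{k+1}$. The $L^2$-distance is then at most $\eta=(Ck/l)^{1/2}$. Choose $l\le Ck^2$ so that $2dk\eta^2\le1/2$.

\emph{Step 3: all functions.} Bisect the unit cube $dk$ times, running cyclically through the coordinates. Let $\Delta_jf$, $1\le j\le dk$, be the associated martingale differences, so that $\|f\|^2=\|(1-E)f\|^2+\sum_j\|\Delta_jf\|^2$. On each box of generation $j-1$, the function $\Delta_jf$ is a multiple of an affine copy of $\omega_1$. Let $T_j$ be the unitary operator obtained by performing Step 2 in all these boxes. The corresponding copies of $\omega_{k+1}$ are annihilated by $E$. Hence $\|ET_j\Delta_jf\|\le\eta\|\Delta_jf\|$, and
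\[
\|\Delta_jf\|^2=\langle T_jf,T_j\Delta_jf\rangle\le\big(\|(1-E)T_jf\|+\eta\|f\|\big)\|\Delta_jf\|.
\]
Summing over $j$ gives $\|f\|^2\le2\|(1-E)f\|^2+4\sum_j\|(1-E)T_jf\|^2$.

Let $W$ perform $T_1,T_1^{-1},T_2,T_2^{-1},\dots$ on consecutive intervals of length $1/(2dk)$, with each move switched on and off smoothly. There are $2dk^2$ moves, and all boxes have bounded aspect ratio. Thus $\|\nabla W\|_\infty\le Ck^2l\le Ck^4$.
\end{proof}

\subsection{The hierarchy of eddies}
For $z\in\{0,1,2,3\}^d$ we partition $\R^d$ into \emph{cells} of two sizes. The large cells are the cubes $z+4j+[0,2]^d$, $j\in\Z^d$. Their complement is a union of unit lattice cubes, which we divide into small cells of side $k^{-12}$. The small cells will keep particles from travelling far. Let $E_z$ average over the cells. Define $W_z(t,x)=aW(t,(x-x_0)/a)$ on each cell $x_0+[0,a]^d$, and extend it $1$-periodically in $t$.

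Fix a sequence $z_1=z_2,\ z_3=z_4,\dots$ in which $z_2,z_4,\dots$ runs periodically through $\{0,1,2,3\}^d$. Set
\[
\ell_n=h^n,\qquad\tau_n=2^{-\lfloor\beta kn\rfloor},\qquad N_n=\tau_n/\tau_{n+1},\qquad m=2dk^5 .
\]
Then $\ell_n^\beta\le\tau_n\le2\ell_n^\beta$, and $N_n\ge h^{-\beta}/2$ is an integer. Divide $[0,1]$ into $N_n$ equal \emph{steps}. Starting from time $0$, group $m$ steps into a \emph{cycle} and $k^8$ cycles into a \emph{burst}. We form $q$ bursts, which is possible for large $k$, and call the remaining interval the \emph{pause}. A \emph{stage} is a burst or the pause. Define
\[
V_n(t,x)=\frac{N_n}{m}\,W_{z_i}\Big(\frac{N_nt}{m},x\Big)\ \text{ in the $i$-th burst},\qquad V_n=0\ \text{ in the pause}.
\]
Then
\begin{equation}\label{eq:V}
\|V_n\|_\infty+\|\nabla V_n\|_\infty\le\frac{CN_n}{k},\qquad
\int_{\text{cycle}}\big(\|V_n(t)\|_\infty+\|\nabla V_n(t)\|_\infty\big)\,dt\le Ck^4 .
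\end{equation}

Let $b_*$ be any smooth $\Z^{1+d}$-periodic divergence-free field. Put $b_{n_0}=b_*$ for a large integer $n_0$. Suppose that $b_n$ has been defined, and let $\Phi^n_{s,t}$ be its flow. A \emph{window of level $n$} is an interval $[a,a+\tau_n]$ with $a\in\tau_n\Z$. On each window we define a chart $Y_t$ and a field $v_n$ by
\[
Y_t(x)=\Phi^n_{a,a+\tau_nt}(\ell_nx),\qquad
v_n(a+\tau_nt,Y_t(x))=\tau_n^{-1}\nabla Y_t(x)\,V_n(t,x),\qquad0\le t\le1 .
\]
Finally, set
\[
b_{n+1}=b_n+\phi_{\ell_{n+1}}*v_n,\qquad b=\lim_{n\to\infty}b_n .
\]
The charts have constant Jacobian, so all these fields are divergence-free. They are $\Z^{1+d}$-periodic, and $v_n$ vanishes at the endpoints of the windows of level $n$.

\begin{lemma}\label{lem:field}
Let $k$ be large, and let $n_0$ be large in terms of $k$ and $b_*$. Then for $n\ge n_0$,
\begin{equation}\label{eq:bn}
\|\nabla b_n\|_\infty+\ell_n\|\nabla^2b_n\|_\infty\le\frac{C}{k\tau_n},\qquad
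\ell_n^{-1}\|v_n\|_\infty+\|\nabla v_n\|_\infty\le\frac{C}{k\tau_{n+1}} .
\end{equation}
In particular $\|\nabla\Phi^n_{s,t}-I\|_\infty\le C/k$ for $|t-s|\le\tau_n$. The field $b$ belongs to $C^\alpha(\R\times\R^d)$. For $\alpha'<\alpha$ it tends to $b_*$ in $C^{\alpha'}$ as $n_0\to\infty$.
\end{lemma}

\begin{proof}
Suppose that the first bound holds at level $n$ with a constant $C_1$. If $k$ is large in terms of $C_1$, Gr\"onwall's inequality gives $\|\ell_n^{-1}\nabla Y_t-I\|_\infty\le1/2$ and $\|\nabla^2Y_t\|_\infty\le\ell_n$. Then \eqref{eq:V} yields the second bound with a constant independent of $C_1$. Therefore
\[
\|\nabla b_{n+1}\|_\infty+\ell_{n+1}\|\nabla^2b_{n+1}\|_\infty\le\frac{C_1}{k\tau_n}+\frac{C_2}{k\tau_{n+1}},
\]
where $C_2$ does not depend on $C_1$. With $C_1=2C_2$ the induction closes. It starts if $n_0$ is large.

In the rest of the proof, $C'$ may depend on $k$ and $b_*$, but not on $n$ or $n_0$. We have $\|v_n\|_\infty\le C'\ell_n^\alpha$ and $\|\nabla v_n\|_\infty\le C'\ell_n^{\alpha-1}$, and so $\|b_n\|_\infty\le C'$. Differentiating the definition of $v_n$ gives
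\[
\partial_tv_n+b_n\cdot\nabla v_n=(\nabla b_n)v_n+\tau_n^{-2}(\nabla Y\,\partial_tV_n)\circ Y^{-1}.
\]
Since $\tau_n\ge\ell_n^\beta\ge\ell_n$, we get $\|\partial_tv_n\|_\infty\le C'\ell_n^{\alpha-1}$. Thus the increment of $b-b_*$ over a space-time distance $r$ is at most $C'\sum_{n\ge n_0}\min\{\ell_n^\alpha,r\ell_n^{\alpha-1}\}\le C'\min\{r,\ell_{n_0}\}^\alpha$. Also $\|b-b_*\|_\infty\le C'\ell_{n_0}^\alpha$.
\end{proof}

\subsection{The equation in a window}
Let $u$ solve \eqref{eq:main} with $A\in\A(\Lambda)$, and fix a window of level $n$. By \eqref{eq:change}, the function $\tilde u(t,x)=u(a+\tau_nt,Y_t(x))$ solves
\begin{equation}\label{eq:normalized}
\partial_t\tilde u+(V_n+w)\cdot\nabla\tilde u=\sigma_n\dv(\tilde A\nabla\tilde u),\qquad\sigma_n=\kappa\tau_n\ell_n^{-2}.
\end{equation}
Here $\tilde A\in\A(2\Lambda)$ and $w=\tau_n(\nabla Y)^{-1}(b-b_n-v_n)\circ Y$. We write $S_{s,t}$ for the transition operators of \eqref{eq:normalized}, and $S_J$ if $J=[s,t]$. We call $S=S_{0,1}$ the \emph{window operator}.

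By \eqref{eq:bn},
\begin{equation}\label{eq:moll}
\|b_{n+1}-b_n-v_n\|_\infty\le C\ell_{n+1}/\tau_{n+1}.
\end{equation}
By \eqref{eq:V}, the integral of $\|v_j(t)\|_\infty$ over a window of level $j$ is at most $Cqk^{12}\ell_j$. So for large $k$,
\begin{equation}\label{eq:w}
\int_0^1\|w(t)\|_\infty\,dt\le Cqk^{12}\,\frac{\tau_n}{\ell_n}\sum_{j>n}\frac{\ell_j}{\tau_j}\le Cqk^{12}h^\alpha\le h^{\alpha/2}.
\end{equation}

Each step $J=[s,t]$ corresponds to a window of level $n+1$. Let $Y'$ be its chart and $S'$ its window operator. Put $G_0=Y_s^{-1}\circ Y_0'$ and $G_1=Y_t^{-1}\circ Y_1'$. The maps $h^{-1}G_0$ and $h^{-1}G_1$ preserve measure and are $2$-bi-Lipschitz, and
\begin{equation}\label{eq:step}
S_J(G_1y,G_0x)=h^{-d}S'(y,x).
\end{equation}
In particular, $D_{S'}(f\circ G_0)=h^{-d}D_{S_J}(f)$, and $[f\circ G_0]_r^2$ is comparable to $h^{-d}[f]_{hr}^2$. The map $G_1\circ G_0^{-1}$ is the flow of $b_{n+1}$ across the step, read in the chart $Y$. Let $\varphi_J$ be the flow of $V_n$ across $J$. By \eqref{eq:V}, \eqref{eq:moll} and Gr\"onwall's inequality,
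\begin{equation}\label{eq:stepflow}
\|\varphi_J^{-1}\circ G_1-G_0\|_\infty\le Ch .
\end{equation}

\section{The iteration over scales}\label{sec:iteration}

In this section $\kappa>0$, $A\in\A(\Lambda)$ and the window of level $n\ge n_0$ are arbitrary. We put
\[
\mu=\alpha\beta/3,\qquad\theta=h^{\mu/3}.
\]

\subsection{Displacement and leakage}
\begin{lemma}\label{lem:range}
If $[s,t]$ lies in one stage, then
\begin{equation}\label{eq:stage}
S_{s,t}(y,x)\le\frac{C}{(\sigma_n(t-s))^{d/2}}\exp\Big(-\frac{(|y-x|-C)_+^2}{C\sigma_n(t-s)}\Big).
\end{equation}
If $[s,t]$ is covered by $j$ stages, then $S_{s,t}$ has range at most $Cj(1+\sigma_n^{1/2})$.
\end{lemma}

\begin{proof}
In the pause, apply Lemma \ref{lem:davies} with $\Theta(x)=x$ and use \eqref{eq:w}.

Consider a burst with index $z$. Let $\vartheta:\R\to\R$ be continuous, with $\vartheta(0)=0$, slope $0$ on $[0,2]+4\Z$ and slope $2$ elsewhere. Define $\Theta(x)$ by applying $\vartheta$ to each coordinate of $x-z$. Then $|\Theta(x)-x|\le C$, and $\Theta$ is constant on each large cell. On the small cells $|W_z|\le Ck^{-12}k^4$, and there are $k^8$ cycles. Together with \eqref{eq:w}, this gives $\int_s^t\|(V_n+w)\cdot\nabla\Theta\|_\infty\le C$. Lemma \ref{lem:davies} now gives \eqref{eq:stage}.

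For the second moment, use total mass one where $|y-x|\le2C$, and \eqref{eq:stage} elsewhere. Subadditivity of the range finishes the proof.
\end{proof}

\begin{lemma}\label{lem:leak}
Suppose either that $J$ is a cycle in a burst with index $z$ and $\sigma_n\le1$, or that $J$ is the pause, $z$ is arbitrary and $\sigma_n\le h^{2\mu}$. Then
\[
\|S_JE_z-E_z\|+\|E_zS_J-E_z\|\le Ck^{10}h^{\mu/2}.
\]
\end{lemma}

\begin{proof}
Put $r=h^\mu$. A cycle has length $m/N_n\le2mh^\beta$. So for large $k$ we have, in both cases, $\sigma_n|J|\le r^2$ and $\int_J\|w\|_\infty\le r$.

Let $g=E_zg$ and $g_r=\phi_r*g$. The functions $g-g_r$ and $\nabla g_r$ vanish at distance more than $r$ from the cell boundaries. They depend only on the values of $g$ within distance $2r$ of these boundaries. That set fills a fraction at most $Ck^{12}r$ of each cell. Hence
\[
\|g-g_r\|+r\|\nabla g_r\|\le Ck^6r^{1/2}\|g\|.
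\]
Since $V_n$ vanishes on the cell boundaries, $|V_n(t)|\le r\|\nabla V_n(t)\|_\infty$ on the support of $\nabla g_r$. By Lemma \ref{lem:H1} and \eqref{eq:V}, $\|S_Jg_r-g_r\|\le Ck^4r\|\nabla g_r\|$. Thus $\|S_Jg-g\|\le Ck^{10}r^{1/2}\|g\|$. The same holds for $S_J^*$.
\end{proof}

\subsection{Bursts and conditional expectations}
\begin{lemma}\label{lem:burst}
Let $\sigma_n\le1$. Suppose that all window operators $S'$ of level $n+1$ satisfy
\[
[f]^2_{1+\sigma_{n+1}^{1/2}}\le KD_{S'}(f),\qquad f\in L^2 .
\]
If $k$ is large in terms of $d,\alpha,\Lambda,q,K$, then $\|S_J-E_z\|\le\theta$ for every burst $J$ with index $z$.
\end{lemma}

\begin{proof}
In this proof $c',C'$ may depend also on $q$ and $K$. Write $E=E_z$ and $r=h(1+\sigma_{n+1}^{1/2})$.

Let $I$ be a step and $T_If=f\circ\varphi_I^{-1}$. By \eqref{eq:step} and the hypothesis, $[f]_r^2\le C'D_{S_I}(f)$. By \eqref{eq:step}, \eqref{eq:stepflow} and Lemma \ref{lem:range} at level $n+1$, the bistochastic operator $T_I^{-1}S_I$ has range at most $C'r$. Lemma \ref{lem:kernel}(2) then gives
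\begin{equation}\label{eq:onestep}
[f]_h+\|S_If-T_If\|\le C'D_{S_I}(f)^{1/2}.
\end{equation}

Let $I_1,\dots,I_m$ be the steps of a cycle in $J$, and let $F=S_{I_m}\cdots S_{I_1}$. Take $f$ with $Ef=0$. Put $u_j=S_{I_j}\cdots S_{I_1}f$ and $f_j=T_{I_j}\cdots T_{I_1}f$. The dissipations $D_{S_{I_{j+1}}}(u_j)$, $0\le j<m$, add up to $D_F(f)$. The $T_I$ are unitary, so \eqref{eq:onestep} and the Cauchy--Schwarz inequality give
\[
[f_j]_h\le[u_j]_h+\|u_j-f_j\|\le C'(mD_F(f))^{1/2},\qquad0\le j<m .
\]
The times in Lemma \ref{lem:mixer} correspond to $j=ik^4$. Apply that lemma in every cell, sum over the cells, and use Lemma \ref{lem:kernel}(1). We obtain $\|f\|^2\le C'kmD_F(f)$. That is,
\[
\|F(1-E)\|\le1-c'k^{-6}.
\]

By Lemma \ref{lem:leak}, $F$ is within $Ck^{10}h^{\mu/2}$ of the contraction $E+(1-E)F(1-E)$. The product of these contractions over the $k^8$ cycles of $J$ is within $(1-c'k^{-6})^{k^8}$ of $E$. Hence, for large $k$,
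\[
\|S_J-E\|\le Ck^{18}2^{-k\mu/2}+e^{-c'k^2}\le\theta .\qedhere
\]
\end{proof}

\subsection{Two-sided bounds in a window}
\begin{proposition}\label{prop:window}
There are $q$, $K$ and $c_0>0$, depending only on $d,\alpha,\Lambda$, such that the following holds for all large $k$. For all $\kappa>0$ and $A\in\A(\Lambda)$, every window operator $S$ of level $n\ge n_0$ satisfies:
\begin{enumerate}
\item $S(y,x)\le\Gamma:=k^{12d+1}$ for all $x,y$;
\item $[f]^2_{1+\sigma_n^{1/2}}\le KD_S(f)$ for all $f\in L^2$;
\item if $\sigma_n\le1$, then $S(y,x)\ge c_0$ for $|y-x|\le1$, and $\|S_J-E_z\|\le\theta$ for each burst $J$ with index $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of $q$.} Let $q_1$ be an even integer with $(q_1-2)\mu/3\ge d+1$, so that $\theta^{q_1-2}h^{-d}\le1/2$. By Lemma \ref{lem:range}, if $\sigma_n\le1$, then the operator of any $q_1+1$ or fewer consecutive stages has range at most some $r_1=r_1(d,\alpha,\Lambda)$.

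Let $Q$ be a unit lattice cube and $f\ge0$. For every $z$ we have $\int_QE_zf\ge2^{-d}\int_Qf$ and $E_z1_Q\ge2^{-d}1_Q$. If $Q'$ is a unit lattice cube that meets $Q$, then for some $z$ the two lie in a common large cell, and $E_zf\ge2^{-d}(\int_Qf)1_{Q'}$. Any $2\cdot4^d$ consecutive indices $z_i$ include every $z$. So the product of the corresponding $E_{z_i}$ maps $f$ to a function that is at least $c(\int_Qf)1_{Q'}$. Iterating, we find an even $q_2$ and $c_0>0$ such that the product of any $q_2$ consecutive $E_{z_i}$ has a kernel $\Pi$ with
\begin{equation}\label{eq:Pi}
\Pi(y,x)\ge8c_0\qquad\text{for }|y-x|\le4r_1+1 .
\end{equation}
These numbers depend only on $d,\alpha,\Lambda$. We fix $q=2q_1+q_2$. From now on $C$ may depend on $q$.

\emph{The case $\sigma_n>1$.} Lemma \ref{lem:davies} gives (1). Put $r=1+\sigma_n^{1/2}$. By \eqref{eq:energy} there is $t\in(0,1)$ such that $g=S_{0,t}f$ satisfies $[g]_r^2\le r^2\|\nabla g\|^2\le CD_S(f)$. Also,
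\[
\|f-S_{0,t}^*g\|^2=\|f\|^2-2\|g\|^2+\|S_{0,t}^*g\|^2\le D_S(f).
\]
By Lemmas \ref{lem:range} and \ref{lem:kernel}(2), $\|S^*_{0,t}g-g\|\le C[g]_r$. This proves (2) with a constant $K_1=K_1(d,\alpha,\Lambda)$.

If $\sigma_n\le1$, the lower bound in (3) implies (2) with a constant $K_2=Cc_0^{-2}$, by Lemma \ref{lem:kernel}(3). Fix $K=\max\{K_1,K_2\}$. Since $\sigma_n$ increases to infinity, we may argue by downward induction on $n$. So let $\sigma_n\le1$, and assume (1) and (2) at level $n+1$. Lemma \ref{lem:burst} gives the assertion about bursts.

\emph{The upper bound.} We claim that the operator $B$ of any $q_1$ consecutive bursts has kernel at most $\Gamma$. This implies (1).

Write $B=B_{j+1}B_j\cdots B_1B_0$ with $j=q_1-2$, one factor for each burst. By \eqref{eq:step} and the induction hypothesis, each factor has kernel at most $\Gamma h^{-d}$. So $\|B_0\|_{L^1\to L^2}$ and $\|B_{j+1}\|_{L^2\to L^\infty}$ are at most $(\Gamma h^{-d})^{1/2}$. Write $B_i=E_i+Z_i$, where $E_i$ is the averaging operator of the burst. Then $\|Z_i\|\le\theta$, $\|Z_i\|_{L^1\to L^1}\le2$ and $\|E_i\|_{L^1\to L^\infty}\le k^{12d}$. From the identity
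\[
B_j\cdots B_1=Z_j\cdots Z_1+\sum_{i=1}^jB_j\cdots B_{i+1}E_iZ_{i-1}\cdots Z_1
\]
we obtain, for $k\ge2^{q_1}$,
\[
\|B\|_{L^1\to L^\infty}\le\Gamma h^{-d}\theta^j+2^jk^{12d}\le\Gamma .
\]

\emph{The lower bound.} Write $S=B'HB$. Here $B$ consists of the first $q_1$ bursts, $H$ of the next $q_2$ bursts, and $B'$ of the last $q_1$ bursts and the pause. The probability densities $B(\cdot,x)$ and $B'(y,\cdot)$ have $L^2$-norm at most $\Gamma^{1/2}$. They give mass at least $1/2$ to the balls of radius $2r_1$ about $x$ and $y$, respectively. Moreover $\|H-\Pi\|\le q_2\theta$, with $\Pi$ as in \eqref{eq:Pi}. For $|y-x|\le1$ and large $k$, we conclude that
\[
S(y,x)=\langle HB(\cdot,x),B'(y,\cdot)\rangle\ge2c_0-q_2\,2^{-k\mu/3}k^{12d+1}\ge c_0 .\qedhere
\]
\end{proof}

\section{Estimates for the heat propagator}\label{sec:HK}

From now on $b$ is the field of Section \ref{sec:construction}, with $q$ as in Proposition \ref{prop:window} and $k$ large. Two more conditions on $k$ appear in the proofs of Theorems \ref{thm:HK} and \ref{thm:limit}. Barred constants $\bc,\bC$ may depend on $d,\alpha,\Lambda$ and on the data $k,n_0,b_*$ of the construction. They never depend on $\kappa\in(0,1]$ or $A\in\A(\Lambda)$.

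By Lemma \ref{lem:range}, there is $r_2=r_2(d,\alpha,\Lambda)\ge1$ that bounds the range of every $S_{s,t}$ when $\sigma_n\le1$. For $0<\tau\le1$ let $n(\tau)$ be the least $n\ge n_0$ with $(48r_2+2)\tau_n\le\tau$. Put
\[
b^\tau=b_{n(\tau)},\qquad\Phi^\tau_{s,t}=\Phi^{n(\tau)}_{s,t}.
\]
Up to barred constants, $\tau_{n(\tau)}$ is comparable to $\tau$ and $\ell_{n(\tau)}$ to $\tau^{1/\beta}$. By \eqref{eq:bn},
\begin{equation}\label{eq:btau}
\|b-b^\tau\|_\infty\le\bC\tau^{\alpha/\beta}=\bC\tau^{1/\beta-1},\qquad\|\nabla b^\tau\|_\infty\le\bC/\tau .
\end{equation}
So $\Phi^\tau_{s,t}$ is $\bC$-bi-Lipschitz for $|t-s|\le4\tau$.

Let $p$ be the propagator of \eqref{eq:main}. Apply Lemma \ref{lem:davies} with $\Theta(x)=x$ in the coordinates of the flow $\Phi^\tau$. We find $\bC_0$ such that, if $0<t-s\le4\tau$ and $\Delta:=|y-\Phi^\tau_{s,t}x|\ge\bC_0(t-s)\tau^{\alpha/\beta}$, then
\begin{equation}\label{eq:tail}
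p(t,y,s,x)\le\frac{\bC}{\big(\Delta+(\kappa(t-s))^{1/2}\big)^{d}}\exp\Big(-\frac{\Delta^2}{\bC\kappa(t-s)}\Big).
\end{equation}

\begin{theorem}\label{thm:HK}
Let $\kappa\in(0,1]$, $A\in\A(\Lambda)$, $0<\tau\le1$ and $\tau\le t-s\le4\tau$. Let $\rho=\rho(\tau)$ be as in \eqref{eq:rho}. Then for all $x,y\in\R^d$,
\[
\frac{\bc}{\rho^d}\,1_{\{|y-\Phi^\tau_{s,t}x|\le\bc\rho\}}\le p(t,y,s,x)\le\frac{\bC}{\rho^d}\exp\Big(-\frac{(|y-\Phi^\tau_{s,t}x|-\bC\tau^{1/\beta})_+^2}{\bC\kappa\tau}\Big).
\]
\end{theorem}

\begin{proof}
Write $n=n(\tau)$, $\ell=\ell_n$ and $\Phi=\Phi^\tau$. The interval $[s,t]$ contains a window of level $n$, so $p\le\Gamma\ell^{-d}$. By Lemma \ref{lem:davies}, also $p\le C(\kappa\tau)^{-d/2}$. Hence $p\le\bC\rho^{-d}$. Together with \eqref{eq:tail}, this proves the upper bound.

Suppose that $\sigma_n>1$. Then $\rho$ is comparable to $(\kappa\tau)^{1/2}$. Pass to the coordinates of $\Phi$, with $\tau$ and $(\kappa\tau)^{1/2}$ as units of time and length. The diffusivity becomes $1$. By \eqref{eq:btau}, the ellipticity constant and the drift are bounded by $\bC$. Aronson's lower bound from Section \ref{ssec:forms} gives the claim.

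Suppose that $\sigma_n\le1$. Then $\rho$ is comparable to $\ell$. Put $\gamma(t')=\Phi_{s,t'}x$ and let $|y-\gamma(t)|\le\ell$. Let $s_0<\dots<s_j$ be the points of $\tau_n\Z$ in $(s,t)$, so that $48r_2\le j\le\bC$. By the definition of $r_2$, the density $p(s_0,\cdot,s,x)$ gives mass at least $1/2$ to $B(\gamma(s_0),6r_2\ell)$. Likewise, $p(t,y,s_j,\cdot)$ gives mass at least $1/2$ to $B(\gamma(s_j),6r_2\ell)$. So it suffices to show that
\[
p(s_j,\gamma(s_j)+e_j,s_0,\gamma(s_0)+e_0)\ge\bc\,\ell^{-d}\qquad\text{for }|e_0|,|e_j|\le6r_2\ell .
\]
Let $e_i$ interpolate linearly between $e_0$ and $e_j$, and put $x_i=\gamma(s_i)+e_i$. By Lemma \ref{lem:field}, for large $k$,
\[
|\Phi_{s_i,s_{i+1}}^{-1}x_{i+1}-x_i|\le\frac{12r_2\ell}{j}+\frac{Cr_2\ell}{k}\le\frac\ell2 .
\]
Proposition \ref{prop:window}(3) gives $p(s_{i+1},y',s_i,x')\ge c_0\ell^{-d}$ for $x'\in B(x_i,\ell/8)$ and $y'\in B(x_{i+1},\ell/8)$. The Chapman--Kolmogorov identity completes the proof.
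\end{proof}

\begin{corollary}\label{cor:diss}
Let $0<t-s\le1$ and $\rho=\rho(t-s)$. For all $x\in\R^d$ and $f\in L^2$,
\begin{gather*}
\bc\,\rho^2\le\iint|y-y'|^2\,p(t,y,s,x)\,p(t,y',s,x)\,dy\,dy'\le\bC\rho^2,\\
\bc\,[f]_\rho^2\le\|f\|^2-\|P_{s,t}f\|^2\le\bC\,[f]_\rho^2 .
\end{gather*}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:HK}, the bistochastic kernel $p(t,\Phi^{t-s}_{s,t}y,s,x)$ has range at most $\bC\rho$. It is at least $\bc\rho^{-d}$ for $|y-x|\le\bc\rho$. This gives the first line, and Lemma \ref{lem:kernel} gives the second.
\end{proof}

\section{Parabolic Harnack inequality}\label{sec:PHI}

Let $0<\tau\le1$, $\rho=\rho(\tau)$ and $a\in\R$, and let $\gamma$ be any trajectory of $b^\tau$. For $0<\delta<1<L$, set
\begin{align*}
Q&=\{(t,y):a<t<a+4\tau,\ |y-\gamma(t)|<L\rho\},\\
Q^-&=\{(t,y):a+\tau<t<a+2\tau,\ |y-\gamma(t)|<\delta\rho\},\\
Q^+&=\{(t,y):a+3\tau<t<a+4\tau,\ |y-\gamma(t)|<\delta\rho\}.
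\end{align*}

\begin{theorem}\label{thm:PHI}
There are constants $\delta$, $L$ and $\bC$ with the following property. For all $\kappa\in(0,1]$, $A\in\A(\Lambda)$ and $\tau,a,\gamma$ as above, every non-negative local weak solution $u$ of \eqref{eq:main} in $Q$ satisfies
\[
\sup_{Q^-}u\le\bC\inf_{Q^+}u .
\]
\end{theorem}

\begin{proof}
We pass from kernel bounds to the Harnack inequality in the spirit of \cite{FS86}. The comparison principle applies in tubes about trajectories, because a time-dependent translation turns them into cylinders.

\emph{Step 1: an integral bound.} For $a<s<a+2\tau$ let $f=u(s,\cdot)1_{B(\gamma(s),2\delta\rho)}$. If $\delta$ is small, Theorem \ref{thm:HK} gives $P_{s,t}f(y)\ge\bc\rho^{-d}\int f$ on $Q^+$. If $L$ is large, \eqref{eq:tail} gives $P_{s,t}f(y)\le\bC(L\rho)^{-d}\int f$ whenever $s<t<a+4\tau$ and $|y-\gamma(t)|=L\rho/2$. Here $\bC$ does not depend on $L$. By comparison, $u\ge P_{s,\cdot}f-\bC(L\rho)^{-d}\int f$ inside this tube. Fixing $L$ large, we get
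\begin{equation}\label{eq:weak}
\int_{B(\gamma(s),2\delta\rho)}u(s,x)\,dx\le\bC\rho^d\inf_{Q^+}u,\qquad a<s<a+2\tau .
\end{equation}

\emph{Step 2: a mean value estimate.} Let $\varepsilon=2^{-1-d/\beta}$. Given a point $(t,y)$ and $0<\eta\le1$, let $\gamma'$ be the trajectory of $b^\tau$ through $(t,y)$. Put $s=t-\eta\tau$ and $r=L'\eta^{1/2}\rho$, and let
\[
T=\{(t',y'):s\le t'\le t,\ |y'-\gamma'(t')|\le r\}.
\]
Choose $\bc_1$ so small that the flow keeps $B(\gamma'(s),\bc_1r)$ within distance $r/2$ of $\gamma'$. Let $g(t',\cdot)=2-2P_{s,t'}1_{B(\gamma'(s),\bc_1r)}$, a non-negative solution. We have $r\ge L'\eta\tau^{1/\beta}$ and $r^2\ge L'^2\kappa\eta\tau$. So by \eqref{eq:tail} we can fix $L'$, independently of $\eta$, such that $g\ge1$ on the lateral boundary of $T$ and $g(t,y)\le\varepsilon$.

Suppose that $T\subset\{a<t'<a+2\tau,\ |y'-\gamma(t')|<2\delta\rho\}$. By comparison,
\[
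u\le P_{s,\cdot}\big(u(s,\cdot)1_{B(\gamma'(s),r)}\big)+g\sup_Tu\qquad\text{in }T.
\]
Theorem \ref{thm:HK} gives $p(t,y,s,\cdot)\le\bC\rho(\eta\tau)^{-d}\le\bC\eta^{-d/\beta}\rho^{-d}$. With \eqref{eq:weak}, we obtain
\begin{equation}\label{eq:mve}
u(t,y)\le\bC\eta^{-d/\beta}\inf_{Q^+}u+\varepsilon\sup_Tu .
\end{equation}

\emph{Step 3: iteration.} Start from $(t_0,y_0)\in Q^-$ and put $\eta_j=2^{-j}\eta_0$. Let $T_j$ be the tube associated with $(t_j,y_j)$ and $\eta_j$, and let $(t_{j+1},y_{j+1})$ maximize $u$ on $T_j$. By \eqref{eq:btau} and Gr\"onwall's inequality, all points $(t',y')$ of these tubes satisfy
\[
t_0-2\eta_0\tau\le t'\le t_0,\qquad|y'-\gamma(t')|\le e^{\bC\eta_0}\big(\delta+4L'\eta_0^{1/2}\big)\rho .
\]
For a small fixed $\eta_0$, the tubes therefore stay in a compact subset of the region allowed in Step 2. On that set $u$ is bounded. Iterating \eqref{eq:mve} gives
\[
u(t_0,y_0)\le\bC\sum_{j\ge0}\varepsilon^j\eta_j^{-d/\beta}\inf_{Q^+}u=2\bC\eta_0^{-d/\beta}\inf_{Q^+}u .\qedhere
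\]
\end{proof}

\begin{corollary}\label{cor:holder}
There is $\nu>0$, independent of $\kappa$ and $A$, with the following property. Let $\Omega\subset\R^{1+d}$ be open and $\Omega'\subset\Omega$ compact. Every bounded local weak solution of \eqref{eq:main} in $\Omega$, or of its adjoint, satisfies
\[
\|u\|_{C^\nu(\Omega')}\le\bC(\Omega,\Omega')\sup_\Omega|u| .
\]
\end{corollary}

\begin{proof}
Fix $(t,y)\in\Omega'$. Let $Q_\tau$ and $Q_\tau^+$ be the above sets with $a+4\tau=t$ and $\gamma(t)=y$. For small $\tau$ we have $Q_\tau\subset\Omega$, uniformly in $\kappa\le1$. Apply Theorem \ref{thm:PHI} to $u-\inf_{Q_\tau}u$ and to $\sup_{Q_\tau}u-u$. This gives $\osc_{Q_\tau^+}u\le(1-\bc)\osc_{Q_\tau}u$.

By \eqref{eq:btau}, the trajectories of $b^\tau$ and $b^{\eta\tau}$ through $(t,y)$ differ by at most $\bC\eta\tau^{1/\beta}$ during the time $4\eta\tau$. Also $\rho(\eta\tau)\le\eta^{1/2}\rho(\tau)$. So $Q_{\eta\tau}\subset Q_\tau^+$ for a small fixed $\eta$, and $\osc_{Q_\tau}u$ decays like a power of $\tau$. The closure of $Q_\tau$ contains all points with time coordinate at most $t$ within distance $\bc\tau^{1/\beta}$ of $(t,y)$. This proves the estimate for \eqref{eq:main}.

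This section has used only \eqref{eq:btau}, \eqref{eq:tail} and Theorem \ref{thm:HK}. The flows are bi-Lipschitz, so these statements hold equally for the time-reversed adjoint equation.
\end{proof}

\section{The limit of vanishing diffusivity}\label{sec:limit}

\begin{theorem}\label{thm:limit}
There is a continuous kernel $p_0(t,y,s,x)$, $s<t$, such that $p\to p_0$ as $\kappa\to0$, locally uniformly on $\{s<t\}$ and uniformly in $A\in\A(\Lambda)$. It is bistochastic. For $\tau=t-s\le1$ it satisfies
\begin{equation}\label{eq:p0}
\bc\,\tau^{-d/\beta}1_{\{|y-\Phi^\tau_{s,t}x|\le\bc\tau^{1/\beta}\}}\le p_0(t,y,s,x)\le\bC\tau^{-d/\beta}1_{\{|y-\Phi^\tau_{s,t}x|\le\bC\tau^{1/\beta}\}} .
\end{equation}
It is the transition density of a Markov process. From every starting time and point, the paths of this process are almost surely $C^1$ solutions of $\dot x=b(t,x)$.
\end{theorem}

\begin{proof}
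\emph{Step 1: limit points.} Let $\kappa_i\to0$ and $A_i\in\A(\Lambda)$. By Theorem \ref{thm:HK} and Corollary \ref{cor:holder}, a subsequence of the propagators converges locally uniformly on $\{s<t\}$. The tails are uniformly small by \eqref{eq:tail}. So the limit is bistochastic and satisfies the Chapman--Kolmogorov identity and \eqref{eq:p0}. The transition operators converge weakly on $L^2$.

In every window, the normalized operators $S_{s,t}$ of the limit have the following properties.
\begin{itemize}
\item[(a)] $S_{s,t}(y,x)=0$ for $|y-x|>C$, by \eqref{eq:stage}.
\item[(b)] $[f]_1^2\le CD_S(f)$ and $[f]_1^2\le CD_{S^*}(f)$, by Proposition \ref{prop:window}(3) and Lemma \ref{lem:kernel}(3).
\item[(c)] $\|S_J-E_z\|\le\theta$ for a burst $J$ with index $z$, and $\|S_JE_z-E_z\|\le\theta$ for the pause $J$ and any $z$. This follows from Proposition \ref{prop:window}(3) and Lemma \ref{lem:leak}.
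\item[(d)] $\langle Sf-f,g\rangle=\int_0^1\langle S_{0,t}f,(V_n+w)\cdot\nabla g\rangle\,dt$ for $f\in L^2$ and $g\in H^1$. Indeed, by \eqref{eq:energy} the diffusion term in the weak formulation is at most $C\sigma_n^{1/2}\|f\|\,\|\nabla g\|$.
\end{itemize}

Take two limit points, with normalized operators $S_{s,t}$ and $\hat S_{s,t}$. Let $\lambda\in[0,\infty]$ be the least constant such that
\[
|\langle(S-\hat S)f,g\rangle|\le\lambda\,[f]_1[g]_1
\]
for all $f,g\in L^2$ and all windows of all levels. We show that $\lambda=0$.

\emph{Step 2: $\lambda$ is finite.} By (a) and Lemma \ref{lem:kernel}(2), $\|(S_{0,t}-\hat S_{0,t})f\|\le C[f]_1$. Hence $|\langle(S-\hat S)f,g\rangle|\le C[f]_1\|g\|$. The drift in (d) is the same for both limit points. So (d), \eqref{eq:V} and \eqref{eq:w} give $|\langle(S-\hat S)f,g\rangle|\le Ck^{12}[f]_1\|\nabla g\|$. Together these show that $\lambda\le Ck^{12}$.

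\emph{Step 3: contraction.} Fix a window. For $J=[s,t]\subset[0,1]$ put
\[
F_J(f)=\|S_{0,s}f\|^2-\|S_{0,t}f\|^2,\qquad\hat F_J(g)=\|\hat S^*_{t,1}g\|^2-\|\hat S^*_{s,1}g\|^2 .
\]
These forms are non-negative and additive in $J$. We have
\[
S-\hat S=\sum_{I=[s,t]}\hat S_{t,1}(S_I-\hat S_I)S_{0,s},
\]
where the sum runs over the steps. To each step apply \eqref{eq:step}, the definition of $\lambda$ and (b), at the next level. Then use the Cauchy--Schwarz inequality within each stage. This gives
\begin{equation}\label{eq:duhamel}
|\langle(S-\hat S)f,g\rangle|\le C\lambda\sum_{\text{steps }I}F_I(f)^{1/2}\hat F_I(g)^{1/2}\le C\lambda\sum_{\text{stages }J}F_J(f)^{1/2}\hat F_J(g)^{1/2}.
\end{equation}

Always $F_J(f)\le\|f\|^2$ and $\hat F_J(g)\le\|g\|^2$. We now use that the bursts come in pairs. Let $J=[s,t]$ be an even-numbered burst or the pause, and let $z$ be the index of the preceding burst. By (c), $S_{0,s}f$ is within $\theta\|f\|$ of a function $f'=E_zf'$ with $\|f'\|\le\|f\|$, and $\|S_Jf'-f'\|\le\theta\|f\|$. Hence $\|S_{0,t}f-S_{0,s}f\|\le3\theta\|f\|$, and $F_J(f)\le6\theta\|f\|^2$. An odd-numbered burst $J$ is followed by one with the same index. The same argument, run backward in time, gives $\hat F_J(g)\le6\theta\|g\|^2$.

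Next we show that a bound $F_J(f)\le\varepsilon\|f\|^2$, valid for all $f$, improves to $F_J(f)\le C\varepsilon[f]_1^2$. By \eqref{eq:D}, $F_J(f)$ is the integral of the non-negative function
\[
e_f=S_J\big((S_{0,s}f)^2\big)-(S_JS_{0,s}f)^2 .
\]
Adding a constant to $f$ does not change $e_f$. By (a), the restriction of $e_f$ to a unit lattice cube $Q$ depends only on the values of $f$ in a concentric ball $B_Q$ of radius $C$. Apply the assumed bound to $(f-f_{B_Q})1_{B_Q}$, where $f_{B_Q}$ is the mean over $B_Q$. By the Poincar\'e inequality and the bounded overlap of the balls,
\[
F_J(f)=\sum_Q\int_Qe_f\le\varepsilon\sum_Q\int_{B_Q}|f-f_{B_Q}|^2\le C\varepsilon[f]_1^2 .
\]
The same applies to $\hat F_J$.

There are $q+1$ stages, so \eqref{eq:duhamel} yields $\lambda\le C\theta^{1/2}\lambda$. The constant does not depend on $k$. For large $k$ it follows that $\lambda=0$. Thus any two limit points agree on all windows, hence at all dyadic times, hence everywhere by continuity. The sequences $\kappa_i$ and $A_i$ were arbitrary, so the asserted convergence follows.

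\emph{Step 4: the paths.} Given $(s,x)$, construct a Markov process $X$ with transition density $p_0$ and $X_s=x$, indexed by the times $t\ge s$ with $t-s$ rational. Note that $1/\beta\ge1+\alpha$. By \eqref{eq:p0}, \eqref{eq:btau} and the H\"older continuity of $b$, almost surely
\[
|X_{t+\tau}-X_t-\tau\,b(t,X_t)|\le\bC\tau^{1+\alpha}
\]
for all such $t$ and all rational $\tau\in(0,1]$. So the path is Lipschitz. Its continuous extension satisfies the same inequality, and therefore $X_t=x+\int_s^tb(t',X_{t'})\,dt'$. By continuity of $p_0$, the extended process has transition density $p_0$.
\end{proof}

By passing to the limit, Corollary \ref{cor:diss} holds for $p_0$ with $\rho(\tau)=\tau^{1/(1-\alpha)}$. So does the Harnack inequality of Theorem \ref{thm:PHI}, for the solutions $u(t,y)=\int p_0(t,y,s,x)f(x)\,dx$ of the transport equation with bounded $f\ge0$ and $s\le a$.

\end{document}
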